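# Stokes droplets with Navier slip in the perfect wetting regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a two-dimensional droplet governed by the Stokes equations with surface tension, Navier slip, and zero contact angle, so that the liquid region ends in two moving cusps. We prove that this free-boundary problem is well posed for thin droplets of arbitrary shape with cusps of order 3/2, uniformly in the thickness. Its solutions converge with a rate to those of the Navier-slip thin-film equation, for as long as the latter remain regular. Thin droplets close to the source-type profile exist for all times and spread like $t^{1/6}$.

We also expand the flow at the contact point to all orders, which answers a question of Gnann for Stokes droplets. The irrational exponent of lubrication theory persists. The leading correction to the cusp, however, is a different term, proportional to the acceleration of the contact point.

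**Contents.** 1. Introduction. 2. The main results. 3. The linear problem. 4. The nonlinear problem.

## 1. Introduction

### 1.1. The Stokes droplet as a classical free-boundary problem

Consider a droplet of unit viscosity and unit surface tension on a flat substrate with slip length $\ell$. Its width is of order one and its height of order $\varepsilon$. We write physical position, time, velocity, and pressure as $(z,\varepsilon y)$, $t/(\varepsilon^2\ell)$, $\varepsilon^2\ell(u,\varepsilon v)$, and $\varepsilon p$. The liquid occupies
$$\Omega(t)=\{a(t)<z<b(t),\ 0<y<h(t,z)\}.$$
Two parameters remain,
$$\sigma=\varepsilon/\ell,\qquad \delta=\varepsilon\ell,\qquad\text{so that }\varepsilon^2=\sigma\delta .$$
Put $\Delta_\varepsilon=\partial_y^2+\varepsilon^2\partial_z^2$, $m=\varepsilon h_z$, $\Gamma=(1+m^2)/(1-m^2)$, and $\kappa=h_{zz}(1+m^2)^{-3/2}$. For slopes $|m|<1$ the problem reads
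$$\sigma p_z=\Delta_\varepsilon u,\quad p_y=\delta\Delta_\varepsilon v,\quad u_z+v_y=0\qquad\text{in }\Omega(t),\tag{1.1a}$$
$$v=0,\quad u_y=\sigma u\qquad\text{at }y=0,\tag{1.1b}$$
$$(1-m^2)(u_y+\varepsilon^2v_z)=4\varepsilon^2h_zu_z,\quad p+2\delta\Gamma u_z=-\kappa\qquad\text{at }y=h,\tag{1.1c}$$
$$h_t+uh_z=v\qquad\text{at }y=h,\tag{1.1d}$$
$$h=h_z=0\ \text{ at }z=a,b,\qquad \dot a=u(t,a,0),\quad \dot b=u(t,b,0).\tag{1.1e}$$
Here (1.1c) is the exact balance of tangential and normal stresses, and (1.1e) expresses *perfect wetting*. Solutions are understood to be classical away from the contact points and to have *finite dissipation*, meaning $\nabla u,\nabla v,p\in L^2(\Omega(t))$.

Formally, $\delta\to0$ leads to the thin-film equation
$$h_t+\Big(\big(h^2+\tfrac\sigma3h^3\big)h_{zzz}\Big)_z=0,\tag{1.2}$$
with $h=h_z=0$ at contact points that move with velocity $\lim hh_{zzz}$. By problem (1.1) with $\delta=0$ we mean (1.2).

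For $\sigma=0$, Giacomelli, Gnann, Knüpfer, and Otto [4] proved that (1.2) is well posed near a traveling wave. Gnann [7] expanded these solutions to all orders in $r$ and $r^\beta$, where $r$ is the distance to the contact point and $\beta=(\sqrt{13}-1)/4$ is the positive root of
$$q(\zeta)=\zeta^2+\tfrac12\zeta-\tfrac34=(\zeta-\beta)(\zeta+\beta+\tfrac12).$$
He named existence, uniqueness, and regularity for the underlying fluid equations as an open problem, and asked whether their velocity has a similar expansion in a moving cusp. We address these questions for (1.1).

### 1.2. Transformations

We first reduce (1.1) to an equation on the substrate. Let $u=\psi_y$ and $v=-\psi_z$, with $\psi=0$ at $y=0$. Let $V=h^{-1}\int_0^hu\,dy$ and $\eta=y/h$, and write
$$\psi=yV+\sigma h^2\phi,\qquad \Delta_\varepsilon\psi=\sigma\omega,\qquad V_1=\delta h_zV_z,\qquad V_2=\delta hV_{zz}.\tag{1.3}$$
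Denote by $\partial_0$ the operator $\varepsilon h\partial_z$ at fixed $\eta$. At fixed $y$ it becomes $\partial=\partial_0-m\eta\partial_\eta$. From $\varepsilon\partial_z(h^jf)=h^{j-1}(\partial+jm)f$ we get
$$\delta\psi_{zz}=\eta V_2+(\partial+m)(\partial+2m)\phi,\qquad u_z=V_z+\sigma\varepsilon^{-1}(\partial+m)\phi_\eta .$$
Equations (1.1a) say that $p_z=\omega_y$ and $p_y=-\varepsilon^2\omega_z$. Hence (1.1a), (1.1b), and the tangential condition in (1.1c) amount to
$$\begin{aligned}
&\omega_{\eta\eta}+(\partial-m)\partial\omega=0,\qquad \phi_{\eta\eta}+(\partial+m)(\partial+2m)\phi=\omega-\eta V_2,\\
&\phi=0,\quad \omega=V+\sigma h\phi_\eta\qquad\text{at }\eta=0,\\
&\phi=0,\quad \omega=2V_2+2(\partial+m)(\partial+2m)\phi+\frac{4\big(V_1+m(\partial+m)\phi_\eta\big)}{1-m^2}\qquad\text{at }\eta=1 .
\end{aligned}\tag{1.4}$$
Differentiate the normal condition in (1.1c) along the surface and multiply by $-h$. This gives $GV=Q$, where $Q=h\kappa_z$ and the *friction operator* $G$ is
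$$GV=\Big[-\omega_\eta+m\partial\omega-2\Gamma V_2-\frac{8\,\partial_0m}{(1-m^2)^2}V_1-2\partial_0\big(\Gamma(\partial+m)\phi_\eta\big)\Big]_{\eta=1}.\tag{1.5}$$
For $\delta=0$ we set $GV=V/(1+\sigma h/3)$ and $Q=hh_{zzz}$.

Condition (1.1d) is $h_t+(hV)_z=0$. We solve it by mass-Lagrangian coordinates, as in [8]. Given a profile $H$ on $I=(a_0,b_0)$, we look for increasing maps $Z(t,\cdot):I\to(a(t),b(t))$ with
$$h(t,Z(t,x))\,Z'(t,x)=H(x),\qquad Z_t=V(t,Z).\tag{1.6}$$
The whole problem becomes $GZ_t=Q$.

The difficulty is that the order of this equation depends on the wavelength. It is four above the length $(\delta h)^{1/2}$, two between $\varepsilon h$ and $(\delta h)^{1/2}$, and one below $\varepsilon h$. In a cusp $h\sim r^{3/2}$ the first range is empty for $r\ll\delta^2$. So, however thin the droplet is, its linearized dynamics at the contact point differs from that of (1.2).

### 1.3. Notation

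We fix $\sigma_1>0$ and $\gamma\in[\frac12,1)$. The parameters always satisfy either $0<\sigma\le\sigma_1$ and $0<\delta\le1$, or $0\le\sigma\le\sigma_1$ and $\delta=0$. Unless stated otherwise, constants in $\lesssim$ and $O(\cdot)$ depend only on $H$, $\sigma_1$, and $\gamma$. In particular $\varepsilon\lesssim\delta^{1/2}$. A prime denotes a spatial derivative, and $\mathrm d$ denotes the Fréchet derivative in $Z$.

### 1.4. Weighted Hölder norms

Let $d(x)=(x-a_0)(b_0-x)/(b_0-a_0)$ and $D=d\,\partial_x$. A *reference droplet* is a function $H=d^{3/2}\mathsf A$, where $\mathsf A$ is positive and continuous on $\bar I$ and every $D^j\mathsf A$ is bounded. By interpolation, $D^j\mathsf A$ tends to zero at the endpoints for $j\ge1$.

For $\delta>0$, define $s\in\mathbb R$ by $\partial_s=\varepsilon H\partial_x$. This variable measures length in units of the local thickness. Let $\mathcal C^j$ be the space of functions with finite $C^{j,1/2}$-norm in $s$, or in $(s,\eta)\in\mathbb R\times[0,1]$. We define Banach spaces by the norms
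$$\begin{aligned}
\|\xi\|_{E_1^0}&=\|\xi\|_\infty+\sum_{j=0}^3\|D^j\xi'\|_\infty,\qquad
\|\xi\|_{E_1}=\|\xi\|_{E_1^0}+\|\partial_sD^3\xi'\|_{\mathcal C^0},\\
\|V\|_{E_0}&=\|V\|_\infty+\delta\|d^{1/2}V'\|_\infty+\delta\|d^{3/2}V''\|_{\mathcal C^2}.
\end{aligned}$$
For $\delta=0$, both $\mathcal C^j$ and $E_0$ mean $C_b(I)$, and $E_1$ means $E_1^0\subset C^4(I)$.

We will often use
$$\|\partial_sf\|_\infty\lesssim\varepsilon\|Df\|_\infty,\qquad \|\partial_sf\|_{\mathcal C^j}\lesssim\varepsilon\|Df\|_{\mathcal C^j},\qquad \partial_s^2V=\sigma H\,\delta(HV')'.\tag{1.7}$$
These imply $\|D^j\xi'\|_{\mathcal C^{4-j}}\lesssim\|\xi\|_{E_1}$ for $j\le3$, and
$$\|V\|_{\mathcal C^4}+\delta\|d^{1/2}V'\|_{\mathcal C^3}\lesssim\|V\|_{E_0},\qquad \|\xi\|_{E_0}+\|D\xi\|_{E_0}\lesssim\|\xi\|_{E_1}.\tag{1.8}$$
Moreover, $\|\xi\|_{E_1}$ is controlled by the parameter-free norm $\|\xi\|_\infty+\sum_{j\le5}\|D^j\xi'\|_\infty$.

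A solution is called *regular* if $Z$ is smooth and $1/Z'$ and all $\partial_t^iD^jZ'$ are bounded on compact intervals of positive times.

## 2. The main results

### 2.1. Statements

**Theorem 2.1 (well-posedness).** *For every reference droplet $H$ there are $\delta_0,T>0$ and $0<\rho_0<\rho$ with the following property. If $\delta\le\delta_0$ and $\|Z_0-\mathrm{id}\|_{E_1}\le\rho_0$, then (1.1) has a regular solution on $(0,T]$ with*
$$\|Z(t)-\mathrm{id}\|_{E_1}\le\rho,\qquad \|Z(t)-Z_0\|_\infty\to0\ \text{ as }t\searrow0.\tag{2.1}$$
*The map $(t,Z_0)\mapsto Z(t)\in E_1$ is analytic. On every interval $(0,T']\subset(0,T]$, this is the only solution satisfying (2.1) for which $t\mapsto Z(t)\in E_1$ is locally $\frac12$-Hölder continuous.*

The choice $Z_0=\mathrm{id}$ corresponds to the initial height $H$. No smallness or compatibility condition is imposed on $H$.

**Theorem 2.2 (lubrication limit).** *Let $Z^0$ be the solution with parameters $(\sigma_0,0)$ and initial height $H$. Suppose that it extends as a regular solution to $(0,T_1]$. If $\delta+|\sigma-\sigma_0|$ is small enough, then the solution $Z$ with parameters $(\sigma,\delta)$ and initial height $H$ also extends regularly to $(0,T_1]$, and*
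$$\|Z(t)-Z^0(t)\|_{E_1^0}+\|Z_t(t)-Z^0_t(t)\|_\infty\le Ct^{-\gamma}\big(\delta^\gamma+|\sigma-\sigma_0|\big),\tag{2.2}$$
*with $C$ independent of $t$, $\sigma$, and $\delta$.*

The *source-type profile* is the even positive solution of $HH'''=x$ on $(-1,1)$ with $H=H'=0$ at $\pm1$. It exists by [2]. By [5], $r^{-3/2}H$ is a positive analytic function of $(r,r^\beta)$ near the endpoints, so $H$ is a reference droplet. With $\Lambda(t)=(1+6t)^{1/6}$, the map $Z=\Lambda\,\mathrm{id}$ is a solution for $\sigma=\delta=0$.

**Theorem 2.3 (global spreading).** *Let $H$ be the source-type profile. If $\sigma+\delta+\|Z_0-\mathrm{id}\|_{E_1}$ is small enough, then the solution extends to a regular solution on $(0,\infty)$. It is analytic in time, and*
$$\sup_{t>0}\|Z'(t)-\Lambda(t)\|_\infty<\infty .\tag{2.3}$$

Finally, put $K=\frac12\mathbb N_0+\beta\mathbb N_0$ and $r=z-a(t)$.

**Theorem 2.4 (the contact point).** *For the solutions of Theorems 2.1–2.3 with $\delta>0$, and for all $t>0$, there are asymptotic expansions as $r\searrow0$,*
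$$h\sim r^{3/2}\sum_{i\in K}h_ir^i,\qquad u\sim\dot a+r\sum_{i\in K}u_ir^i,\qquad v\sim r^{3/2}\sum_{i\in K}v_ir^i,\qquad p\sim r^{-1/2}\sum_{i\in K}p_ir^i.$$
*The coefficients are smooth in $t$ and polynomial in $\eta$, and the expansions may be differentiated. With $A=h_0>0$ we have*
$$\dot a=-\tfrac38A^2,\qquad h=Ar^{3/2}-\frac{16\,\delta\,\ddot a}{5\,\dot a}\,r^2+h_\beta r^{3/2+\beta}+O(r^{5/2}),\tag{2.4}$$
$$u=\dot a-\frac{\ddot a}{5\dot a}\,r+O(r^{3/2}),\qquad p=-\tfrac34Ar^{-1/2}+O(1).$$
*The constants here depend on the solution and are locally uniform in $t$. The reflected statement holds at $b(t)$.*

### 2.2. Discussion

The closest result for the fluid equations is due to Gnann, Knüpfer, Lam, Masmoudi, and Sauer [9]. They prove local well-posedness and corner expansions near a resting wedge of small *positive* angle, for small data that satisfy two compatibility conditions. Stokes flow near equilibria with a dynamic contact angle is treated in [13, 20]. In perfect wetting the domain is not Lipschitz, and there is no equilibrium droplet to perturb.

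The lubrication limit has been justified for Stokes films without contact points [12], and for Hele-Shaw flow with contact points [6, 14]. Our plan of deducing it from estimates uniform in the aspect ratio follows Knüpfer and Masmoudi [14]. The extensions [10, 11] of [4, 7] concern the thin-film equation only. We know of no earlier existence theorem or lubrication limit for (1.1).

The term of order $r^2$ in (2.4) comes from extensional viscous stress. It has no counterpart in [7], and it dominates $r^{3/2+\beta}$ because $\beta>\frac12$. It does occur. Indeed, if $\ddot a$ vanished identically in Theorem 2.3, then $\dot a<0<\dot b$ would make the width grow linearly, contradicting (2.3). By analyticity, $\ddot a$ has only isolated zeros for these solutions.

The results are restricted to thin two-dimensional droplets without inertia, and uniqueness is asserted only in the class of Theorem 2.1. The constants are not uniform in the no-slip limit $\sigma\to\infty$.

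### 2.3. Transformation into the original variables

A droplet of height $h_*$ and width $w_*$ on a substrate with slip length $\ell_*$ has $\sigma\sim h_*/\ell_*$ and $\delta\sim h_*\ell_*/w_*^2$. Thus, for given shape, height, and slip length, Theorem 2.1 covers all sufficiently wide droplets.

By (1.6), $h(t,Z)/h^0(t,Z^0)=(Z^0)'/Z'$. Hence (2.2) bounds the *relative* error of the height up to the contact points. Integration in time also gives
$$|a-a^0|+|b-b^0|\le C\big(\delta^\gamma+|\sigma-\sigma_0|\big).$$

In Theorem 2.3, put $l=(b-a)/2$ and $c=(a+b)/2$. Then (2.3) gives $|(Z-c)/l-x|\lesssim d(x)/\Lambda$. Since $|H'|\lesssim H/d$, we obtain, uniformly on the support,
$$l(t)=(6t)^{1/6}+O(1),\qquad h(t,z)=\frac1l\,H\Big(\frac{z-c}{l}\Big)\big(1+O(t^{-1/6})\big).$$

### 2.4. Outline

Section 3 computes $G$ up to a small error and proves that the linearized evolution is sectorial, uniformly in the parameters. The central step is Proposition 3.5. Section 4 derives the four theorems.

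## 3. The linear problem

We use two standard facts on pseudodifferential operators in $s$ with symbols in $S^l_{1,0}$; see [19, Chapters 7 and 13].

- An operator of integer order $l$ maps $\mathcal C^{j+l}$ to $\mathcal C^j$, for $j,j+l\ge0$, with norm bounded by finitely many seminorms of its symbol.
- $\operatorname{Op}(n_1)\operatorname{Op}(n_2)-\operatorname{Op}(n_1n_2)$ has order $l_1+l_2-1$, with seminorms bounded by products of those of $n_1$ and $\partial_sn_2$.

If $n_2$ depends on $s$ only through $\varsigma:=\sigma H$, this remainder is $O(\varepsilon)$ by (1.7). We denote Fourier multipliers by their symbols, with $k$ dual to $s$.

### 3.1. The friction operator

We allow the density $H$ in (1.6) to be multiplied by a function $e$. All quantities are regarded as functions of $x$, so that
$$h=eH/Z',\qquad \partial_z=(Z')^{-1}\partial_x,\qquad \partial_0=e(Z')^{-2}\partial_s .$$
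Let $\mathcal B$ be the set of complex pairs $(Z,e)$ with $\|Z-\mathrm{id}\|_{E_1}<R$ and $\sum_{j\le3}\|D^j(e-1)\|_{\mathcal C^{4-j}}<R$. We decrease $R$ and $\delta_0$ finitely many times below. Define
$$\mathsf C=k\coth k,\quad \mathsf S=\frac k{\sinh k},\quad N=\frac{\mathsf C-\mathsf S^2}{2k^2},\quad g_0=\frac{(\mathsf{SC})^2}{1+\varsigma N},\quad g_1=2(\mathsf C+\mathsf S^2).$$
These symbols are smooth, even, and positive, with $N(0)=\frac13$ and $g_1(0)=4$. Put
$$G^\flat V=\operatorname{Op}(g_0)V-g_1\big[\delta(HV')'\big]\quad(\delta>0),\qquad G^\flat V=\frac V{1+\varsigma/3}\quad(\delta=0).$$

**Lemma 3.1.** *Let $R$ and $\delta_0$ be small and $0<\delta\le\delta_0$. For $(Z,e)\in\mathcal B$ and $V\in E_0$, system (1.4) has a unique solution $(\omega,\phi)\in\mathcal C^2\times\mathcal C^4$. The solution operator, the operator $G:E_0\to\mathcal C^1$, and $Q\in\mathcal C^1$ are holomorphic and uniformly bounded on $\mathcal B$. Moreover,*
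$$\Big\|GV-\frac V{1+\sigma h/3}\Big\|_{\mathcal C^1}\lesssim\delta\|V\|_{E_1},\qquad \|Q-hh_{zzz}\|_{\mathcal C^1}\lesssim\delta,\tag{3.1}$$
$$\|G(\mathrm{id},1)V-G^\flat V\|_{\mathcal C^1}\lesssim\varepsilon\|V\|_{E_0}.\tag{3.2}$$

The assertions about $G$ and $Q$ hold trivially for $\delta=0$.

*Proof.* The spaces $\mathcal C^j$ are Banach algebras. Hence $d^{j-3/2}\partial_z^jh\in\mathcal C^{4-j}$, for $j\le3$, and the operator $V\mapsto(V,V_1,V_2)\in\mathcal C^4\times\mathcal C^3\times\mathcal C^2$ are bounded and holomorphic on $\mathcal B$. Also $m=O(\varepsilon)$ in $\mathcal C^3$, and $\partial_0m=\varepsilon^2hh_{zz}=O(\varepsilon^2)$ in $\mathcal C^2$. The claims on $Q$ follow from
$$Q=hh_{zzz}(1+m^2)^{-3/2}-3\varepsilon^2hh_zh_{zz}^2(1+m^2)^{-5/2}.$$

*Solvability.* On pairs with $\phi=0$ at $\eta=0,1$, the operator defined by (1.4) differs by $O(\varepsilon+R)$ from
$$(\omega,\phi)\mapsto\big(\Delta\omega,\ \Delta\phi-\omega,\ (\omega-\varsigma\phi_\eta)|_{\eta=0},\ \omega|_{\eta=1}\big)\in\mathcal C^0\times\mathcal C^2\times\mathcal C^2\times\mathcal C^2,\tag{3.3}$$
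where $\Delta=\partial_s^2+\partial_\eta^2$. The Dirichlet problem for $\Delta$ on the strip is uniquely solvable in these spaces. It therefore suffices to determine $\omega_0=\omega|_{\eta=0}$.

Put $e_1(\eta)=\sinh k\eta/\sinh k$ and $e_0(\eta)=e_1(1-\eta)$. If $\phi_{\eta\eta}-k^2\phi=f$ with zero boundary values, then $\phi_\eta(0)=-\int_0^1fe_0$ and $\phi_\eta(1)=\int_0^1fe_1$. Direct integration gives
$$\int e_0^2=\int e_1^2=N,\quad \int e_0e_1=\frac{\mathsf S(\mathsf C-1)}{2k^2}=:N_1,\quad \int\eta e_0=\frac{1-\mathsf S}{k^2},\quad \int\eta e_1=\frac{\mathsf C-1}{k^2}.$$
So the third component of (3.3) prescribes $(1+\varsigma N)\omega_0$ in $\mathcal C^2$. The operator $\operatorname{Op}((1+\varsigma N)^{-1})$ inverts $1+\varsigma N$ on both sides up to $O(\varepsilon)$. Neumann series now invert (3.3) and (1.4), uniformly and holomorphically.

*Proof of (3.1).* Put $W=V/(1+\sigma h/3)$ and insert
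$$\omega=(1-\eta)W,\qquad \phi=\big(\tfrac12\eta^2-\tfrac16\eta^3-\tfrac13\eta\big)W$$
into (1.4) and (1.5). Each residual term contains $V_1$, or $V_2$, or two factors from $\{\partial_0,m\}$. It is therefore $O(\delta+\varepsilon^2)\|V\|_{E_1}$ in the required norm. Since $-\omega_\eta=W$, the uniform solvability gives (3.1).

*Proof of (3.2).* Let $(Z,e)=(\mathrm{id},1)$ and $\|V\|_{E_0}=1$. We write $\approx$ for equality up to $O(\varepsilon)$. Dropping the terms containing $m$, we have $\omega|_{\eta=1}\approx2V_2+4V_1$. The integrals above then give
$$(1+\varsigma N)\omega_0\approx V-\varsigma\Big(\frac{\mathsf{SC}-1}{k^2}V_2+4N_1V_1\Big),\qquad GV\approx\mathsf{SC}\,\omega_0-g_1(V_1+V_2)+4k^2NV_1 .$$
Now $\varsigma V_1=m\,\partial_sV\approx0$ and $\varsigma(V_1+V_2)=\partial_s^2V$. Commuting $\varsigma$ with the multipliers yields $(1+\varsigma N)\omega_0\approx\mathsf{SC}\,V$. Finally, $k^2NV_1\approx0$ because $\partial_sV_1=O(\varepsilon)$ in $\mathcal C^2$. ∎

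**Lemma 3.2.** *Let $0<\delta\le\delta_0$, let $(Z,e)\in\mathcal B$ and $V\in E_0$ be real, and assume $GV=Q$. Then (1.3) defines a solution of (1.1a)–(1.1c) with finite dissipation, and $u-V\to0$ at the contact points. There is no other solution with finite dissipation on this droplet.*

*Proof.* Here constants may depend on the parameters. Reverse the steps of Section 1.2, and choose the additive constant in $p$ so that the normal condition holds. The formulas there show that $\nabla u$, $\nabla v$, and $p$ are $O(d^{-1/2})$, hence square integrable. They also give $u-V=\sigma h\phi_\eta$.

Let $\mathbf u$ be the difference of two solutions in physical variables, with stress $\mathsf T\in L^2$ and mean horizontal velocity $\bar u$. We have $|\bar u_z|^2\lesssim h^{-1}\int_0^h|\nabla\mathbf u|^2dy$, and hence $|\bar u|\lesssim d^{-1/4}$. Poincaré's inequality in $y$ then gives $\|\mathbf u\|_{L^2(\{r<d<2r\})}\lesssim r$.

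Test the homogeneous system with $\chi(z)\mathbf u$, where $\chi$ cuts off the set $\{d<r\}$. The cutoff error is bounded by a multiple of $\|\mathsf T\|_{L^2(\{d<2r\})}$, which tends to zero with $r$. So the symmetric gradient of $\mathbf u$ and its trace on the substrate vanish. Thus $\mathbf u=0$, and the pressures agree. ∎

### 3.2. Model problems

The derivative of $-hh_{zzz}$ with respect to $Z$ at $(\mathrm{id},1)$ is
$$L\xi=H^2\xi''''+4HH'\xi'''+6HH''\xi''+5HH'''\xi'.\tag{3.4}$$
For $H=Ar^{3/2}$ on the half-line, where we put $D=r\partial_r$, it equals $A^2L_0$ with
$$L_0f=(r^3f'')''-\tfrac32(rf')'-\tfrac38f'=(D+\tfrac52)\,q(D)f'.\tag{3.5}$$

The first lemma treats frozen coefficients and covers all three ranges of wavelengths.

**Lemma 3.3.** *Let $0<\varsigma\le\sigma_1\|H\|_\infty$ be constant, $g=g_0+k^2g_1/\varsigma$, and $\operatorname{Re}\mu\ge0$. For compactly supported $V\in\mathcal C^4$ with $\mu V\in\mathcal C^5$,*
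$$\|V\|_{\mathcal C^1}+\varsigma^{-1}\|\partial_s^2V\|_{\mathcal C^2}+\|\mu\partial_s^4V\|_{\mathcal C^1}\lesssim\|(g+\mu k^4)V\|_{\mathcal C^1}.$$

*Proof.* Suppose that a multiplier $n$ satisfies, for some $k_0>0$,
$$|n|\lesssim\min(1,k_0/|k|),\qquad |\partial_kn|\lesssim\min(1/k_0,k_0/k^2).\tag{3.6}$$
Then the $L^1$-norm of its kernel is $\lesssim\|n\|_2^{1/2}\|\partial_kn\|_2^{1/2}\lesssim1$.

With $\langle k\rangle=(1+k^2)^{1/2}$, the symbol $g$ is comparable to $1+k^2\langle k\rangle/\varsigma$, and $|\partial_kg|\lesssim|k|\langle k\rangle/\varsigma$. Hence $1/g$ satisfies (3.6) with $k_0=\varsigma^{1/2}$.

For $\mu\ne0$, consider
$$n=\frac g{g+\mu k^4},\qquad \theta(k)=\frac{|\mu|k^4}{1+k^2\langle k\rangle/\varsigma}.$$
Since $\operatorname{Re}\mu\ge0$, we have $|n|\lesssim(1+\theta)^{-1}$ and $|k\partial_kn|\lesssim\theta(1+\theta)^{-2}$. The function $\theta(k)/k$ increases for $k>0$. So (3.6) holds with $k_0$ defined by $\theta(k_0)=1$.

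This bounds $gV$, $V$, and $\mu\partial_s^4V$ in $\mathcal C^1$. The remaining term equals $g_1^{-1}(g_0V-gV)$, and $g_1^{-1}$ has order $-1$. ∎

The second lemma describes the contact point.

**Lemma 3.4.** *(a) Let $\alpha_1\ge0$ and $\operatorname{Re}\alpha_2\ge0$. Let $f\in C_b([0,\infty))$ solve*
$$f-\alpha_1(r^{3/2}f')'+\alpha_2L_0f=0\quad\text{on }(0,\infty),$$
*with $\alpha_1r^{1/2}f'$ and $\alpha_2D^jf'$, $j\le3$, bounded. Then $f=0$.*

*(b) Let $\operatorname{Re}\mu\ge0$. Let $W\in C^2((0,\infty))$ be bounded and solve*
$$\big(D^2+2D-\tfrac32-\mu r^{1/2}\big)W=\frac3{8r}\int_0^rW .$$
*Then $W=0$.*

*Proof.* (a) The function $f$ is smooth for $r>0$. For $M\ge1$, the rescaled function $f_M(r)=f(Mr)$ solves the same equation with coefficients $\alpha_1M^{-1/2}$ and $\alpha_2M^{-1}$. Test it with $\chi^4\bar f_M$, where $\chi\in C_c^\infty((\frac12,4))$ equals one on $[1,2]$.

The three leading terms lie in one quadrant of $\mathbb C$, so the modulus of their sum controls each of them. Young's inequality and interpolation absorb the other terms and give
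$$\int\chi^4\big(|f_M|^2+\alpha_1M^{-1/2}|f_M'|^2+|\alpha_2|M^{-1}|f_M''|^2\big)\le CM^{-1/2}\int_{1/2}^4|f_M|^2.$$
Since $f$ is bounded, iteration shows that both sides decay faster than any power of $M$.

We may therefore test the equation with $\bar f$ on $(0,\infty)$. The boundary terms from the second- and fourth-order parts vanish at $0$ by the assumed bounds. We obtain
$$\int|f|^2+\alpha_1\int r^{3/2}|f'|^2+\alpha_2J=0,\qquad \operatorname{Re}J=\int\big(r^3|f''|^2+\tfrac32r|f'|^2\big)+\tfrac3{16}|f(0)|^2.$$
If $\alpha_2=0$, the term $\alpha_2J$ is absent and $f=0$. Otherwise, divide by $\alpha_2$ and take real parts.

(b) Where $W\ne0$ we have $(D^2+2D-\frac32)|W|\ge-\frac38\|W\|_\infty$. The maximum principle for bounded functions of $\log r\in\mathbb R$ gives $\frac32\|W\|_\infty\le\frac38\|W\|_\infty$. ∎

### 3.3. The resolvent estimate

**Proposition 3.5.** *There are $\delta_0,\nu_0>0$ such that the following holds for $\delta\le\delta_0$, $|\nu|\le\nu_0$, and $\operatorname{Re}\nu\ge0$. For each $f\in\mathcal C^1$ there is exactly one $V\in E_0$ with $\nu V\in E_1$ and $G^\flat V+L(\nu V)=f$. It satisfies*
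$$\|V\|_{E_0}+\|\nu V\|_{E_1}\lesssim\|f\|_{\mathcal C^1}.$$

*Proof.* We prove the estimate by a blow-up argument in the manner of [18]. If it fails, there are sequences, whose index $n$ we mostly suppress, with $\delta\to0$, $\nu\to0$, $\xi=\nu V$, and
$$\|V\|_{E_0}+\|\xi\|_{E_1}=1,\qquad G^\flat V+L\xi\to0\ \text{ in }\mathcal C^1.\tag{3.7}$$
The case $\nu=\delta=0$ is trivial, so we may assume that $r_*=\max(|\nu|,\delta^2)$ is positive. We pass to subsequences freely. By reflection it suffices to discuss the left endpoint, and we put $A=\mathsf A(a_0)$.

The symbols $g_0-g_0|_{k=0}$ and $g_1-4$ vanish at $k=0$. Hence
$$G^\flat V=\frac V{1+\varsigma/3}-4\delta(HV')'+\partial_sB+O(\varepsilon),$$
with $B$ uniformly bounded. Under any rescaling $x=a_0+r_nr$ with $r_n\to0$, we have $\partial_s=\varepsilon Hr_n^{-1}\partial_r$, and the coefficient tends to zero in $C^1_{\rm loc}$. Consequently
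$$V-4\delta(HV')'+L\xi\to0\quad\text{as distributions in }r\in(0,\infty).\tag{3.8}$$

*Step 1: for every $M$, $V\to0$ uniformly on $\{d\le Mr_*\}$.* Take $r_n=r_*$ and $f_n(r)=V(a_0+r_*r)$. If $r_*=|\nu|$, then $|f_n'|\le1$. If $r_*=\delta^2$, then $|f_n'|\lesssim r^{-1/2}$ on bounded intervals. So $f_n$ converges locally uniformly on $[0,\infty)$.

By (3.7) and (3.8), the limit satisfies the hypotheses of Lemma 3.4(a) with
$$\alpha_1=4A\lim\delta r_*^{-1/2},\qquad \alpha_2=A^2\lim\nu/r_*.$$
It therefore vanishes.

*Step 2: $\xi'\to0$ and $\delta d^{1/2}V'\to0$ uniformly on $I$.* On $\{d\ge Mr_*\}$ we interpolate on intervals of length comparable to $d$. The bounds $|\xi|\le d/M$ and $|\xi''|\le1/d$ give $|\xi'|\lesssim M^{-1/2}$. The bounds $|V|\le1$ and $\delta|V''|\le d^{-3/2}$ give
$$\delta d^{1/2}|V'|\lesssim\delta d^{-1/2}+(\delta d^{-1/2})^{1/2}\lesssim M^{-1/4}.$$

It remains to consider points $a_0+r_n$ with $r_n/r_*$ bounded. Set
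$$W_n(r)=\xi'(a_0+r_nr),\qquad P_n(r)=\delta r_n^{-1}(HV')(a_0+r_nr).$$
Then $|P_n|\lesssim r$, and $P_n'$ and $D^jW_n$, $j\le3$, are bounded. Let $W$ and $P$ be locally uniform limits. By Step 1 the term $V$ drops out of (3.8). Integrating the limit equation from $0$ and using (3.5), we find
$$4P=A^2\Big(r\big(D^2+2D-\tfrac32\big)W-\tfrac38\int_0^rW\Big).\tag{3.9}$$
On the other hand, $\nu P_n=\delta r_n^{1/2}(A+o(1))r^{3/2}W_n$. There are two cases.

- If $\delta r_n^{1/2}/|\nu|\to\infty$, which includes $\nu=0$, this identity gives $W=0$.
- Otherwise $4P=A^2\mu r^{3/2}W$ for some $\mu$ with $\operatorname{Re}\mu\ge0$, and $W=0$ by Lemma 3.4(b).

In both cases (3.9) gives $P=0$. Evaluating at $r=1$ completes the step.

*Step 3: the highest derivatives.* Assume first that $\delta>0$, and put $\Theta=\varepsilon^{-4}H^{-2}$. By Step 2, interpolation, and (1.7), the functions $\delta d^{1/2}V'$ and $D^j\xi'$, $j\le2$, tend to zero in $\mathcal C^2$. Hence, in $\mathcal C^1$,
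$$L\xi=\mathsf A^2D^3\xi'+o(1)=\Theta\partial_s^4\xi+o(1).$$
By (3.7) there are points $x_n$ such that, on the unit $s$-interval $J_n$ around $x_n$,
$$|V(x_n)|+\|\varsigma^{-1}\partial_s^2V\|_{\mathcal C^2(J_n)}+\|\Theta\partial_s^4\xi\|_{\mathcal C^1(J_n)}\gtrsim1.\tag{3.10}$$

Put $d_n=d(x_n)$. Choose $c_n=V(x_n)$ if $d_n/r_*$ stays bounded, and $c_n=0$ if $d_n/r_*\to\infty$. Then, on $\{|x-x_n|\le d_n/2\}$,
$$c_n\to0,\qquad \nu(V-c_n)/d\to0,\qquad \delta(V-c_n)/d^{1/2}\to0.\tag{3.11}$$
In the first case this follows from Steps 1 and 2. In the second it follows from $|V|\le1$.

Fix a small $\vartheta>0$ and $\chi_0\in C_c^\infty((-1,1))$ equal to one near $0$. Put
$$\chi(x)=\chi_0\Big(\frac{x-x_n}{\vartheta d_n}\Big),\qquad \tilde V=\chi(V-c_n).$$
All $s$-derivatives of $\chi$ tend to zero, and $\chi=1$ on $J_n$ for large $n$. Leibniz' rule in $x$, Step 2, and (3.11) give
$$\tilde V=\chi V+o(1),\qquad \varsigma^{-1}\partial_s^2\tilde V=\chi\varsigma^{-1}\partial_s^2V+o(1),\qquad \nu\Theta\partial_s^4\tilde V=\chi\Theta\partial_s^4\xi+o(1),$$
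in $\mathcal C^2$, $\mathcal C^2$, and $\mathcal C^1$, respectively.

On the support of $\chi$, the ratios $\varsigma/\varsigma(x_n)$ and $\Theta/\Theta(x_n)$ equal $1+O(\vartheta)$, and their $s$-derivatives tend to zero. Multiply the equation in (3.7) by $\chi$ and commute $\chi$ with the multipliers. With $g$ frozen at $x_n$, this yields
$$\big\|(g+\nu\Theta(x_n)k^4)\tilde V\big\|_{\mathcal C^1}\le C\vartheta+o(1),$$
where $C$ is independent of $\vartheta$. For small $\vartheta$, Lemma 3.3 contradicts (3.10).

If $\delta=0$, we use the same cutoff with supremum norms and the Fourier transform in $x$. The frozen symbol is $g+\nu H(x_n)^2k^4$ with a constant $g$ comparable to one. The multiplier $g/(g+\nu H(x_n)^2k^4)$ satisfies (3.6), so the same contradiction results.

*Step 4: surjectivity.* Fix the parameters, and let $\nu\ne0$. In the variable $\tau\in\mathbb R$ with $\partial_\tau=D$, the expression $L\xi$ is a third-order operator applied to $\xi'$, and its coefficients converge as $\tau\to\pm\infty$. By (3.5), the limiting solutions at either end behave like $d^\beta$, $d^{-\beta-1/2}$, and $d^{-5/2}$.

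An ordinary differential operator with hyperbolic limits is Fredholm on bounded continuous functions. Its index is the sum of the numbers of decaying modes at the two ends, minus its order [17]. Here this is $1+1-3=-1$. Adding the constants, we see that $L:E_1^0\to C_b(I)$ has index zero.

The preimage of $\mathcal C^1$ under $L$ is $E_1$. So $L:E_1\to\mathcal C^1$ is Fredholm with nonnegative index. The embedding $E_1\subset E_0$ is compact, because it gains both a derivative and a factor $d^{1/2}$. Hence $G^\flat+\nu L$ has nonnegative index. It is injective by the estimate, and therefore bijective.

For $\nu=0$ and $\delta>0$, let $\nu\searrow0$ in the solutions just found. They are bounded in $E_0$, and $L(\nu V)\to0$ in distributions. Any limit solves $G^\flat V=f$. ∎

### 3.4. The linearized evolution

By Proposition 3.5 with $\nu=0$ and Lemma 3.1, the operator $G$ is uniformly invertible on $\mathcal B$ if $R$ and $\delta_0$ are small. Thus
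$$F(Z,e)=G^{-1}Q$$
is a uniformly bounded holomorphic map $\mathcal B\to E_0$. By Lemma 3.2, problem (1.1) is equivalent to
$$Z_t=F(Z,1)\tag{3.12}$$
as long as $(Z,1)\in\mathcal B$. Put $F_0=F(\mathrm{id},1)$ and $\mathcal L=\mathrm dF(\mathrm{id},1)$.

**Proposition 3.6.** *(a) For each $\vartheta>0$ there are $C_\vartheta,\delta_\vartheta>0$ such that, for $\delta\le\delta_\vartheta$, some $V^*\in E_1$ satisfies $\|V^*\|_{E_1}\le C_\vartheta$ and $\|F_0-V^*\|_{E_0}\lesssim\vartheta$.*

*(b) There are $\delta_0,\mu_0>0$ such that, for $\delta\le\delta_0$ and $\operatorname{Re}\mu\ge\mu_0$, the operator $\mu-\mathcal L:E_1\to E_0$ is bijective and*
$$|\mu|\|\xi\|_{E_0}+\|\xi\|_{E_1}\lesssim\|(\mu-\mathcal L)\xi\|_{E_0}.\tag{3.13}$$

*Proof.* (a) The function $(1+\sigma H/3)HH'''$ is continuous on $\bar I$ and has bounded $D$-derivatives. Choose $V^*\in C^\infty(\bar I)$ uniformly $\vartheta$-close to it, with bounds independent of $\sigma$. By (3.1) and (1.7),
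$$\|GV^*-Q\|_{\mathcal C^1}\le C\vartheta+C_\vartheta\delta^{1/2}\quad\text{at }(\mathrm{id},1).$$
Now apply $G^{-1}$.

(b) We have $G\mathcal L\xi=\mathrm dQ[\xi]-\mathrm dG[\xi]F_0$. Cauchy's estimate, applied to (3.1), gives
$$\mathrm dQ[\xi]=-L\xi+O(\delta)\|\xi\|_{E_1},\qquad \mathrm dG[\xi]V^*=\frac{\sigma HV^*\xi'}{3(1+\sigma H/3)^2}+O(C_\vartheta\delta)\|\xi\|_{E_1}.$$
By (a), $\mathrm dG[\xi](F_0-V^*)=O(\vartheta)\|\xi\|_{E_1}$. Interpolation gives $\|H\xi'\|_\infty\le\vartheta\|\xi\|_{E_1}+C_\vartheta\|\xi\|_\infty$. The $s$-derivatives of the explicit term are $O(C_\vartheta\varepsilon)\|\xi\|_{E_1}$ by (1.7). Together with (3.2), we obtain for small $\delta$
$$\|\mathcal L\xi+(G^\flat)^{-1}L\xi\|_{E_0}\le C\vartheta\|\xi\|_{E_1}+C_\vartheta\|\xi\|_{E_0}.$$
Proposition 3.5, with $\nu=1/\mu$ and $V=\mu\xi$, proves the assertion for $-(G^\flat)^{-1}L$ in place of $\mathcal L$. Choose $\vartheta$ small, then $\mu_0$ large, and conclude by a Neumann series. ∎

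## 4. The nonlinear problem

### 4.1. Existence, uniqueness, and regularity

For $T\le1$, $\theta\in\{0,\gamma\}$, and a Banach space $E$, put
$$\|f\|_{X_\theta(E)}=\sup_{0<t\le T}t^\theta\|f(t)\|_E+\sup_{t/2\le t'<t\le T}t^{\theta+1/2}\frac{\|f(t)-f(t')\|_E}{(t-t')^{1/2}}.$$
We use the following result [15, Sections 2.1 and 4.3], which does not require a dense domain. By (3.13), $\mathcal L$ generates an analytic semigroup on $E_0$. For $\xi_0\in E_1$ and $f\in X_\theta(E_0)$, variation of constants gives the unique classical solution of $\xi_t=\mathcal L\xi+f$ with $\xi(0)=\xi_0$, and
$$\|\xi\|_{X_\theta(E_1)}\lesssim\|\xi_0\|_{E_1}+\|f\|_{X_\theta(E_0)}.\tag{4.1}$$
The constant depends only on $\theta$, on the norm of $\mathcal L$, and on the constants in (3.13).

*Proof of Theorem 2.1.* Write $Z=\mathrm{id}+\xi$ and $F(Z,1)=F_0+\mathcal L\xi+\mathcal R(\xi)$. For functions with values in the $E_1$-ball of radius $R/2$, Cauchy's estimates give
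$$\|\mathcal R(\xi)\|_{X_0(E_0)}\lesssim\sup_t\|\xi(t)\|_{E_1}\,\|\xi\|_{X_0(E_1)},\tag{4.2}$$
$$\|\mathcal R(\xi)-\mathcal R(\tilde\xi)\|_{X_\theta(E_0)}\lesssim\big(\|\xi\|_{X_0(E_1)}+\|\tilde\xi\|_{X_0(E_1)}\big)\|\xi-\tilde\xi\|_{X_\theta(E_1)}.\tag{4.3}$$

*Existence.* We solve
$$\xi(t)=e^{t\mathcal L}\xi_0+\int_0^te^{(t-t')\mathcal L}\big(F_0+\mathcal R(\xi(t'))\big)\,dt'.$$
By (4.1) and (4.3), the right-hand side has Lipschitz constant at most $\frac12$ on a ball of some fixed radius $\rho_*$ in $X_0(E_1)$. Splitting $F_0=(F_0-V^*)+V^*$, we see that the contribution of $F_0$ has norm $\lesssim\iota$, where
$$\iota=\|F_0-V^*\|_{E_0}+T\|V^*\|_{E_1}.$$
Fix $\rho\ll\rho_*$. By Proposition 3.6(a) we can choose $\rho_0$ and $\vartheta$, and then $\delta_0$ and $T$, so that $\rho_0+\iota\ll\rho$. The ball of radius $\rho$ is then invariant. Its fixed point depends holomorphically on $\xi_0$ and is real for real data.

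*Uniqueness.* Let $\xi$ belong to any solution in the stated class. For $t_0>0$, the shifted function $\xi(t_0+\cdot)$ lies in $X_0(E_1)$. By (4.1) and (4.2), its norm $M$ satisfies $M\le C(\rho+\iota)+C\rho M$. Letting $t_0\to0$ gives $\|\xi\|_{X_0(E_1)}\le\rho_*$. So $\xi$ is the fixed point.

*Analyticity.* We use Angenent's parameter trick [1]. The contraction also solves $Z_t=\lambda F(Z,1)$ for complex $|\lambda-1|<\rho_0$, holomorphically in $\lambda$. For real $\lambda\le1$ the solution is $Z(\lambda t)$. Hence $Z$ extends holomorphically to the discs $|t'-t|<\rho_0t$, where it solves (3.12) and satisfies $\|Z-\mathrm{id}\|_{E_1}\le\rho$. On slightly smaller discs,
$$\|Z_t\|_{E_0}\lesssim1,\qquad \|Z_t\|_{E_1}\lesssim1/t.\tag{4.4}$$

*Regularity.* Let $\Phi_\tau$ be the flow of the vector field $D$, with $|\tau|$ small. Put
$$Z^\tau=Z\circ\Phi_\tau,\qquad e_\tau=\Phi_\tau'\,\frac{H\circ\Phi_\tau}H=(\Phi_\tau')^{5/2}\,\frac{\mathsf A\circ\Phi_\tau}{\mathsf A}.$$
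The function $e_\tau$ depends smoothly on $\tau$ in the norm used for $\mathcal B$. Composition with $\Phi_\tau$ is uniformly bounded on our spaces. Since $(Z^\tau,e_\tau)$ is a relabeling of $(Z,1)$, we have
$$\mu_0Z^\tau-F(Z^\tau,e_\tau)=(\mu_0Z-Z_t)\circ\Phi_\tau=:Y^\tau .$$
By (3.13) and the inverse function theorem, $Z^\tau\in E_1$ is a holomorphic function of $Y^\tau\in E_0$ and $e_\tau$, with bounded derivatives, provided $\rho$ was chosen small.

Suppose that $\tau\mapsto Z^\tau\in E_1$ is of class $C^{j-1,1}$, locally uniformly in complex $t$. For $j=0$ this means bounded, which we know. By Cauchy's formula in $t$, the same holds for $Y^\tau$. Since $\partial_\tau Y^\tau=DY^\tau$, estimate (1.8) shows that $Y^\tau$ is of class $C^{j,1}$ with values in $E_0$. Hence $Z^\tau$ is of class $C^{j,1}$ with values in $E_1$.

By induction, $Z^\tau$ is smooth in $(t,\tau)$ with values in $E_1$. Differentiating at $\tau=0$ shows that the solution is regular. ∎

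For $\delta>0$, Lemma 3.1 now shows that $(\omega,\phi)\circ\Phi_\tau$ is smooth in $(t,\tau)$ with values in $\mathcal C^2\times\mathcal C^4$. The equations in (1.4) can be solved for $\omega_{\eta\eta}$ and $\phi_{\eta\eta}$. Therefore
$$\text{all }\ \partial_t^iD^j\partial_\eta^l(\omega,\phi)\ \text{ are bounded, locally uniformly in }t>0.\tag{4.5}$$

### 4.2. The expansion at the contact point

*Proof of Theorem 2.4.* We use only that the solution is regular and satisfies (4.5). The solutions of Theorems 2.2 and 2.3 will be pieced together from those of Theorem 2.1, so they are covered. The argument for $h$ also applies to every regular solution with $\delta=0$. Constants may depend on the solution.

*Classes of functions.* We work in the variables $(t,r,\eta)$, with $r$ small and $D=r\partial_r$. Let $\mathcal A^\theta$ consist of the functions for which all $\partial_t^iD^j\partial_\eta^lf$ are $O(r^\theta)$, locally uniformly in $t$. For $n\in\frac12\mathbb N_0$, let $\mathcal P^n$ consist of the functions
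$$\sum_{i\in K,\ i<n}f_i(t,\eta)r^i+\mathcal A^n,$$
with $f_i$ smooth in $t$ and polynomial in $\eta$.

This class is preserved by products, by $\partial_t$, $D$, and $\partial_\eta$, by integration in $\eta$, and by the averages $r^{-j-1}\int_0^r\tilde r^jf\,d\tilde r$ with $j\ge0$. Smooth functions of its $\eta$-independent elements belong to it. Moreover, $r^{1/2}\mathcal P^n\subset\mathcal P^{n+1/2}$.

The quotient $r/(x-a_0)$ is an average of $Z'$. So the change from $(t,\log(x-a_0))$ to $(t,\log r)$ and its inverse have bounded derivatives of all orders. Hence $\omega,\phi\in\mathcal A^0$, and $h=r^{3/2}f^2$ with $f\in\mathcal A^0=\mathcal P^0$ bounded below by a positive constant.

*Reduction to an ordinary differential equation.* Suppose that $f\in\mathcal P^n$. Conservation of mass gives
$$V-\dot a=-\frac1h\int_0^r\partial_th\in r\mathcal P^n,\tag{4.6}$$
where $\partial_t$ is taken at fixed $r$. Thus $m,V_1,V_2\in r^{1/2}\mathcal P^n$. Each of $m$, $\partial_0$, and $\partial$ gains a factor $r^{1/2}$.

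Let $U=(\omega,\phi)$, and let $U_0\in\mathcal P^n$ solve
$$\omega_{\eta\eta}=0,\quad \phi_{\eta\eta}=\omega-\eta V_2,\quad \phi|_{\eta=0,1}=0,\quad \omega|_{\eta=0}=V,\quad \omega|_{\eta=1}=2V_2+\frac{4V_1}{1-m^2}.$$
Every other term in (1.4) gains at least a factor $r$. Integration in $\eta$ therefore gives $U=U_0+\mathcal KU$, where the linear operator $\mathcal K$ maps $\mathcal A^j$ to $\mathcal A^{j+1}$ and $r^j\mathcal P^n$ to $r^{j+1}\mathcal P^n$. Finitely many iterations yield $U-U_0\in r\mathcal P^n$.

Inserting this into (1.5), we find that $GV=Q$ becomes
$$hh_{rrr}=\dot a-4\delta(hV_r)_r+r\mathcal P^n.$$
For $\delta=0$ this follows directly from the definition of $G$. We integrate from $r=0$ and use
$$hh_{rr}-\tfrac12h_r^2=2rf^3\big(D^2+\tfrac12D-\tfrac3{16}\big)f.$$
The result is
$$\big(D^2+\tfrac12D-\tfrac3{16}\big)f=\frac{\dot a-4\delta r^{-1}hV_r}{2f^3}+r\mathcal P^n,\qquad r^{-1}hV_r\in r^{1/2}\mathcal P^n.\tag{4.7}$$

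*The leading term.* Take $n=0$. Averaging (4.7) over long intervals of $\log r$ near $-\infty$ shows that $\dot a<0$. Define $A>0$ by $\dot a=-\frac38A^2$, and write $f=A^{1/2}(1+w)$. Then
$$\big(D^2+\tfrac12D\big)w=\tfrac3{16}\big(1+w-(1+w)^{-3}\big)+r^{1/2}\mathcal P^n.\tag{4.8}$$
The first term on the right equals $cw$ with a function $c\ge\frac3{16}$. For the operator $D^2+\frac12D-c$, both $r^{1/5}$ and $r^{-1/2}$ are strict supersolutions. Compare $\pm w$ with $Cr^{1/5}+\vartheta r^{-1/2}$ and let $\vartheta\to0$. This gives $w=O(r^{1/5})$, and interpolation gives $w\in\mathcal A^{1/6}$.

*Induction.* Equation (4.8) has the form
$$q(D)w=\mathfrak n(w)+r^{1/2}\mathcal P^n,\tag{4.9}$$
with a smooth function $\mathfrak n(w)=O(w^2)$. Integrating the two first-order factors of $q(D)$ gives the following implication: if $w\in\mathcal A^0$ and $q(D)w\in\mathcal A^\theta$ with $0<\theta\ne\beta$, then $w\in c(t)r^\beta+\mathcal A^\theta$ with $c$ smooth. Two applications give first $w\in\mathcal A^{1/3}$ and then $w\in\mathcal A^{1/2}$. So $f\in\mathcal P^{1/2}$.

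Now let $f\in\mathcal P^n$ with $n\ge\frac12$. Since $w\in\mathcal A^{1/2}$, we have $\mathfrak n(w)\in\mathcal P^{n+1/2}\cap\mathcal A^1$. The right-hand side of (4.9) thus lies in $\mathcal P^{n+1/2}$. It contains no term $r^\beta$, because $\beta<1$ and $\beta-\frac12\notin K$.

As $q(i)\ne0$ for all other $i\in K$, we can solve term by term and apply the implication to the remainder. Hence $f\in\mathcal P^{n+1/2}$.

This proves the expansions of $h$, $V$, $\omega$, and $\phi$. Those of $u$, $v$, and $p$ follow from $u=V+\sigma h\phi_\eta$, $v=-\psi_z$, $p_\eta=-\varepsilon\partial\omega$, and (1.1c).

*The first coefficients.* By (4.6), $V_r=-\frac25\dot A/A+O(r^{1/2})$. The terms of order $r^{1/2}$ in (4.7) give
$$q(\tfrac12)\,w_{1/2}=\tfrac45\delta\dot A/A^2.$$
Since $q(\frac12)=-\frac14$ and $\dot A/A=\ddot a/(2\dot a)$, we get $h_{1/2}=2Aw_{1/2}=-\frac{16}5\delta\ddot a/\dot a$. The stated formulas follow. ∎

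### 4.3. The lubrication limit

**Lemma 4.1.** *Let $Z$ and $Z^0$ be solutions from Theorem 2.1 with parameters $(\sigma,\delta)$ and $(\sigma_0,0)$, and with data $Z_0$ and $Z_0^0$. Then, for $0<t\le T$,*
$$\|Z-Z^0\|_{E_1^0}+\|Z_t-Z_t^0\|_\infty\lesssim t^{-\gamma}\big(\|Z_0-Z_0^0\|_{E_1^0}+\delta^\gamma+|\sigma-\sigma_0|\big).\tag{4.10}$$
*If $\delta>0$, then also*
$$\|\partial_sD^3Z'(t)\|_{\mathcal C^0}\lesssim\delta^{1/2}/t.\tag{4.11}$$

*Proof.* From $GZ_t=Q$, (3.1), and (4.4), we obtain on the complex discs
$$\big\|Z_t-(1+\tfrac\sigma3h)hh_{zzz}\big\|_{\mathcal C^1}\lesssim\min(1,\delta/t).\tag{4.12}$$
Hence $Z$ solves (3.12) for the parameters $(\sigma_0,0)$ up to an error term. By Cauchy's estimate in $t$, this error has norm $\lesssim\delta^\gamma+|\sigma-\sigma_0|$ in $X_\gamma(C_b(I))$.

Both $Z-\mathrm{id}$ and $Z^0-\mathrm{id}$ have norm at most $\rho$ in $X_0(E_1^0)$. Apply (4.1) and (4.3), for the parameters $(\sigma_0,0)$ and $\theta=\gamma$, to their difference. The nonlinear term is absorbed because $\rho$ is small. This bounds $Z-Z^0$, and the equation then bounds its time derivative.

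For (4.11), observe that $hh_{zzz}$ equals $-\mathsf A^2(Z')^{-6}D^3Z'$ plus terms involving only $D^jZ'$ with $j\le2$. By (1.7), the $s$-derivatives of these terms and of the coefficient are $O(\varepsilon)$ in $\mathcal C^0$. By (4.4), $\partial_sZ_t=O(\varepsilon/t)$. Now apply $\partial_s$ in (4.12). ∎

*Proof of Theorem 2.2.* Let $T'\le T_1$ be the supremum of the times up to which $Z$ exists and satisfies (2.2) and (4.11), for all sufficiently small $\delta+|\sigma-\sigma_0|$. By Lemma 4.1, $T'>0$.

By Section 4.2, $h^0(T')$ is a reference droplet. Relabel both solutions by $x\mapsto Z^0(T',x)$. This changes the norms only by factors independent of the parameters, and it preserves (4.11). Let $\tilde T$, $\tilde\rho_0$, and $\tilde\rho$ be the constants of Theorem 2.1 for the new reference droplet. Decrease $\tilde T$ so that $\|Z^0(t)-\mathrm{id}\|_{E_1}\le\tilde\rho_0/2$ for $|t-T'|\le\tilde T$, uniformly in the parameters.

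Choose $T'-\tilde T/2<t_1<t_2<T'$. On $[t_1,t_2]$, estimates (2.2) and (4.11) show that $\|Z-Z^0\|_{E_1}\to0$. So Theorem 2.1 and Lemma 4.1 apply with initial time $t_1$. By uniqueness, the new solutions agree with $Z$ on $[t_1,t_2]$ and with $Z^0$ wherever both are defined.

They give both estimates from $t_2$ up to $\min(T_1,t_1+\tilde T)$. Hence $T'=T_1$, and the endpoint is included. ∎

### 4.4. Global spreading

*Proof of Theorem 2.3.* We iterate the local result with a rescaling, as in the renormalization method of [3].

*The spectrum.* Since $HH'''=x$, integration gives $4HH''-2H'^2=2(x^2-1)$. The analogous observation for linear mobility appears in [8]. Formula (3.4) becomes
$$L\xi=(H^2\xi'')''-2\big((1-x^2)\xi'\big)'+x\xi'.$$
For $\xi\in E_1^0$ of mean zero, the Legendre inequality $\int(1-x^2)|\xi'|^2\ge2\int|\xi|^2$ gives
$$\operatorname{Re}\int\bar\xi L\xi=\int\Big(H^2|\xi''|^2+2(1-x^2)|\xi'|^2-\tfrac12|\xi|^2\Big)+\frac{|\xi(1)|^2+|\xi(-1)|^2}2\ge\tfrac72\int|\xi|^2.$$
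Adding a constant to $Z$ merely translates the droplet, so we work modulo constants. On this quotient every eigenvalue of $L$ has real part at least $\frac72$.

For $\sigma=\delta=0$ we have $\mathcal L=-L$. The operator $e^{-tL}$ is compact on $E_1^0$, since it maps $C_b(I)$ to $E_1^0$. Its spectral radius on the quotient is therefore at most $e^{-7t/2}$.

*One step for the thin-film equation.* Choose $T_0\le\min(T/3,1/6)$ so small that $\Lambda\,\mathrm{id}$ satisfies (2.1) on $(0,3T_0]$, and put $\lambda=\Lambda(T_0)$. For $\sigma=\delta=0$, the map
$$\mathcal T:\ \xi_0\mapsto\lambda^{-1}Z^0(T_0)-\mathrm{id}$$
is holomorphic near $0$ and fixes $0$.

For these parameters, $F$ is homogeneous of degree $-5$ in $Z$. So the linearization along $\Lambda\,\mathrm{id}$ is $\xi_t=-\Lambda^{-6}L\xi$, and
$$\mathrm d\mathcal T(0)=\lambda^{-1}e^{-L\log\lambda}.$$
This operator has spectral radius at most $\lambda^{-9/2}$ on the quotient. Hence there is an equivalent norm $|\cdot|$ on the quotient in which $|\mathcal T\xi|\le\lambda^{-2}|\xi|$ for small $\xi$.

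*Iteration.* If $Z$ solves (1.1) with parameters $(\sigma,\delta)$, then $\lambda^{-1}Z(\lambda^6t)$ solves it with parameters $(\lambda^{-1}\sigma,\lambda^{-3}\delta)$. This is a change of the unit of length in Section 1.1.

Starting from $\xi_0=Z_0-\mathrm{id}$, let $Z^{(j)}$ be the solution with datum $\mathrm{id}+\xi_j$ and parameters $(\lambda^{-j}\sigma,\lambda^{-3j}\delta)$. Put
$$\xi_{j+1}=\lambda^{-1}Z^{(j)}(T_0)-\mathrm{id},$$
translated to have mean zero. The norm of $E_1$ does not increase when $\varepsilon$ decreases. So Lemma 4.1, with $\sigma_0=0$, gives
$$|\xi_{j+1}|\le\lambda^{-2}|\xi_j|+C(\sigma+\delta^{1/2})\lambda^{-j},\qquad \|\xi_{j+1}\|_{E_1}\lesssim|\xi_{j+1}|+\delta^{1/2}.$$
For small data and parameters, induction shows that $\|\xi_j\|_{E_1}\le\rho_0$ for all $j$ and that
$$|\xi_j|\lesssim\big(|\xi_0|+\sigma+\delta^{1/2}\big)\lambda^{-j}.$$

Let $t_j=(\lambda^{6j}-1)/6$. Up to translations, define
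$$Z(t_j+\lambda^{6j}t)=\lambda^jZ^{(j)}(t),\qquad 0<t\le3T_0.$$
By uniqueness and analyticity these pieces agree where they overlap. They form a global regular solution that is analytic in time.

Comparing $Z^{(j)}$ with $\Lambda\,\mathrm{id}$ in (4.10) gives $\|(Z^{(j)})'(t)-\Lambda(t)\|_\infty\lesssim\lambda^{-j}$ for $T_0\le t\le3T_0$. Since $\lambda^6\le2$, the corresponding intervals cover $[T_0,\infty)$. As $\Lambda(t_j+\lambda^{6j}t)=\lambda^j\Lambda(t)$, estimate (2.3) follows. ∎
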